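# The Infrared Limit of Massive SLE(4) is SLE(6)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Massive SLE(4) is the zero level line of the massive Gaussian free field with boundary values $\pm\lambda$. Below the correlation length it looks like SLE(4). We prove that above the correlation length it looks like SLE(6): as the mass tends to infinity, the source of its Loewner equation converges to $\sqrt6$ times a Brownian motion. We also prove Cardy's formula for the sign of the lattice massive field, with no restriction on how fine the mesh is compared with the correlation length. The proof decomposes the gradient of Smirnov's observable into local operators of definite chirality, and shows that the sum of such an operator along an interface measures displacement.

## 1 Introduction

A near-critical interface has a correlation length $1/m$, and so raises two separate questions. At shorter distances one asks how the critical SLE is deformed. At longer distances one asks which fixed point takes over.

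Bauer, Bernard and Cantini [BBC] answered the first question for the massive free boson. The source of the Loewner equation acquires an explicit drift, and the density with respect to SLE(4) is a ratio of partition functions. This ultraviolet picture is part of the program of Makarov and Smirnov [MS]. It has been made rigorous for massive SLE(4) by Papon [P], and for other free theories in [CW, F1, O2].

On the second question, [BBC] predicted that an off-critical interface should look in the infrared like another SLE, with a new parameter $\kappa_{ir}$. For the free boson the natural guess is percolation. The sign of the massive field has short-range correlations and is symmetric under exchange of the two colors, which suggests $\kappa_{ir}=6$. Girsanov's theorem does not see this, since the source has quadratic variation $4t$ for every finite mass. What is needed is a universality theorem for critical percolation.

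Smirnov proved conformal invariance of percolation on the triangular lattice [Sm]. A recent preprint of OpenAI [O1] proves Cardy's formula for Voronoi percolation. It starts from an orthogonality identity valid on any planar triangulation. Feng [F2] has outlined a heuristic argument of the same kind for the high-temperature Ising model, whose spins are fair coins attached to small clusters.

By a theorem of Lupu [L], the signs of the lattice free field are also fair coins attached to clusters. But here clusters occur on every scale between the mesh and $1/m$. The estimates of [O1] involve the sum of the squared diameters of the triangles, and we have no bound on this sum that survives the continuum limit. We therefore need operators that live above the correlation length and are insensitive to the structure below it.

## 2 Summary

We normalize the field by the action $\frac12\int(|\nabla\varphi|^2+m^2\varphi^2)$ and put $\lambda=\sqrt{\pi/8}$. Let $D$ be a bounded Jordan domain with smooth boundary and two marked boundary points $x_0,x_\infty$. The field equals $\lambda$ on the left arc and $-\lambda$ on the right arc. Its zero level line from $x_0$ to $x_\infty$ is massive SLE(4). We map it to the upper half plane by a fixed conformal map, and call $\xi^{[m]}_t$ its source (driving function).

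**Theorem 1.** *As $m\to\infty$, $\xi^{[m]}$ converges in law to $\sqrt6\,B$, uniformly on bounded time intervals, where $B$ is a standard Brownian motion.*

By scaling, this is also the limit of large domains at fixed mass. We deduce it from a statement on the triangular lattice $\delta\mathbb T$.

**Theorem 2.** *Let $m_n\to\infty$ and $m_n\delta_n\to0$, at arbitrary rates.*

*(i) In lattice domains approximating $D$, the source of the sign interface of the massive field with boundary values $\pm\lambda$ converges in law to $\sqrt6\,B$.*

*(ii) For the whole-plane field, the probability that a smooth quadrilateral is crossed by positive vertices converges to Cardy's formula.*

Convergence to SLE(6) is meant in the sense of the source. We do not treat uniform convergence of the curves, nor boundary values without the symmetry $\varphi\to-\varphi$.

The proof has three steps.

1. We write the gradient of Smirnov's observable as a convergent sum of bounded local operators of definite chirality.
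2. Operators of equal chirality at distinct points are orthogonal. Hence their sums around large closed curves are negligible. A gluing argument then shows that their sums along open curves are linear functions of the displacement.
3. This gives a first-order equation for the observable, which rotation invariance identifies as the Cauchy–Riemann equation.

The orthogonality of triangles, the labels and rims used to express it, and the plan of passing from closed sums to open ones come from [O1]. The mesoscopic operators, their estimates and the gluing argument below are different, and no theorem of [O1] is assumed.

The paper is organized as follows. Section 3 sets up the model. Sections 4, 5 and 6 carry out the three steps. Appendix A contains the estimates specific to the free field, Appendix B the percolation estimates, and Appendix C a planar lemma.

## 3 Basics and notations

### 3.1 Continuum and lattice curves

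Massive SLE(4) is the level line of the massless field reweighted by $\exp(-\frac{m^2}2\int{:}\varphi^2{:})$ [P, Theorem 1.1]. The lattice field is piecewise affine, with the action above and the mass term replaced by a Riemann sum. Lattice domains converge to $D$ uniformly as parametrized marked boundaries. Positive vertices are called black, and interfaces run on the dual hexagonal lattice.

For $m=0$, in a lattice polygon, the lattice field and its interface converge jointly to the free field and its level line, sources included [SS1, SS2]. The centered lattice mass term converges in $L^2$ to the Wick square, and the corresponding weights are bounded in every $L^p$. So the same convergence holds for each fixed $m$. When lattice polygons approach $D$, the continuum weights, pulled back to $D$ by conformal maps, converge as well.

Given $m_n\to\infty$, we can therefore choose $\delta_n$ and the domains so that the laws of the lattice and continuum sources are within $1/n$ of each other. Thus Theorem 2 implies Theorem 1. From now on we fix a sequence as in Theorem 2 and drop the index $n$. It suffices to prove each assertion along a subsequence of any given subsequence.

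### 3.2 Cells

Extend the field to the edges by Brownian bridges. The sign clusters of this extension are the clusters of a Poisson soup of massive random walk loops. Given the clusters, their signs are independent and fair [L].

Take the union of the hexagons of each cluster, fill its holes, and keep the maximal sets so obtained. We call them *cells*. Their boundaries form a plane graph $\Gamma$ with degrees at most three. Given $\Gamma$, the cells have independent fair colors, and all large interfaces lie on $\Gamma$.

In $D$, the clusters attached to the boundary have frozen colors, and the other cells are called *free*. We write $\mathbf P,\mathbf E$ for the full law and $P_\Gamma,E_\Gamma$ for the law given $\Gamma$.

### 3.3 Crossing estimates

The following proposition is proved in Appendices A and B.

**Proposition 1.** *There is $c>0$ such that the following holds for each fixed $\epsilon>0$.*

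*(a) With probability tending to one, all cells meeting $B(0,1/\epsilon)$ have diameter at most $\epsilon$. The configurations in subsets of this disc at distance at least $\epsilon$ are asymptotically independent in total variation. In $D$, the free cells are small and the frozen regions are close to their arcs. On compact subsets of $D$, the configuration can be coupled to agree with the whole-plane one with probability tending to one.*

*(b) With probability tending to one, every rectangle in $B(0,1/\epsilon)$ with sides at least $\epsilon$ and aspect ratio at most $100$ has a black lengthwise crossing with $P_\Gamma$-probability at least $c$.*

*(c) If $\epsilon$ is small, then with probability at least $1-\epsilon-o(1)$ the following holds for all $z\in\overline D$. The $P_\Gamma$-probability that a monochromatic path of free cells joins $B(z,\epsilon)$ to distance $\sqrt\epsilon$ is at most $\epsilon^c$.*

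Choose $r=r_n\to0$ so slowly that the whole-plane statements in (a) and (b) hold with $\epsilon=r^2$, with errors smaller than every power of $r$. The quantities in Sections 4 and 5 have moments bounded by powers of $1/r$. We may therefore discard the exceptional $\Gamma$ and treat separated regions as independent.

Discs of radius at least $r$ are rounded to unions of cells. "Squares" and "axes" refer to two lattice directions. Grids are dyadic multiples of the mesh, so their translations preserve the law. The constants $c,C$ may change from line to line.

A *strand* is a subpath of an interface. A *passage* of a curve through a region is a maximal subpath inside the region. Let $N(z;R,R')$ be the number of strands crossing the annulus with center $z$ and radii $R$ and $R'\ge2R$. By (b) and the van den Berg–Kesten inequality,
$$E_\Gamma N^p\le C_p(R/R')^c. \tag{1}$$
In Appendix B we prove the four-arm bound
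$$\mathbf E\big(E_\Gamma[N\mathbf 1_{N\ge4}]\big)^2\le C(R/R')^{2+2c}. \tag{2}$$

Call the annulus *clean* if $N(z;R,t)\le2$ and $N(z;2t,R')\le2$ for some $t\in[2R,R'/4]$. Consider the first dyadic $t$ for which the first inequality holds, and apply (2) on both sides of it. This gives
$$\mathbf P(\text{not clean})\le C(R/R')^{1+c}. \tag{3}$$

### 3.4 Defects, labels and the observable

An *extension* is a finite connected plane graph $G$, with degrees at most three, which coincides with $\Gamma$ in a specified region. Elsewhere it may depend arbitrarily on $\Gamma$. Fair colors on its faces make the interfaces a uniform even subgraph.

Given an even number of edge midpoints, called *defects*, we also consider the uniform subgraph with odd degree exactly at these points. It is obtained from the even ensemble by adding, modulo two, any fixed paths pairing the defects. We write $P_{u,v}$ for the ensemble with defects $u,v$. We write $P_u$ when the other defects are understood and far away. Let $u(z)$ be the midpoint closest to $z$.

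A *label* is a pair $\Lambda=(L,C)$, where $L$ is an interface loop and $C$ is a component of $G\setminus L$. We use the following terms.

- The *color* of the label is that of the cells along $L$ on the side of $C$.
- Its *size* is $\min(\operatorname{diam}L,\operatorname{diam}C)$.
- Its *tags* are the vertices of $L$ whose third edge lies in $C$.

Consecutive tags along $L$ share a cell. Joining them through these cells gives the *rim*, a closed curve which we orient with $C$ on its left. By planarity, the tags of different components on the same side of $L$ do not interlace.

Adding a path inside $C$ shows that, for a fixed loop $L$,
$$P_{u,v}(L\text{ occurs})=P(L\text{ occurs})\,\mathbf 1\{u,v\text{ lie in one component of }G\setminus L\}. \tag{4}$$

An extension *with terminals* has three pendant edges in its outer face, numbered counterclockwise by $\mathbb Z/3$, each carrying a defect. Place a fourth defect at $u$, and let $J$ be the terminal joined to it. With $\tau=e^{2\pi i/3}$, Smirnov's observable in the form of [KS] is
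$$F_G(z)=E_{u(z)}\,\tau^J .$$

Join the three terminals at a new vertex. Let $P^j$ be the even ensemble conditioned on a loop $L$ using the two terminals other than $j$. This event has probability $1/4$. Let $\Lambda_j=(L,C)$ be the label with $C$ containing terminal $j$. By color symmetry we may take it black. By (4),
$$P_u(J=j)=P^j(u\in C).$$

The next lemma, proved in Appendix C, says that a clean annulus screens the outside.

**Lemma 2.** *Suppose that the annulus $(z;R,R')$ is clean. Take any extension of $\Gamma\cap B(z,R')$ and any colors outside this disc. Consider the labels with a tag in $B(z,R/2)$ for which both $L$ and $C$ reach $\partial B(z,R')$.*

*(i) There is at most one such label of each color. Its tags in $B(z,R/2)$ lie on a single passage of $L$, and on a single passage of the rim, through $B(z,R')$.*

*(ii) The color and the configuration in $B(z,R')$ determine $L$ and $C$ inside $B(z,R/2)$. They also determine the conditional law, given $L$, of the edges in $B(z,R/2)$ under $P_{u,v}$, for $u\in C\cap B(z,R/2)$ and any $v\in C\setminus B(z,R'/2)$.*

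*(iii) If such a label exists for some choice of the outside, it exists when the outside is a single cell of that color.*

## 4 Chiral operators

### 4.1 Local operators

An *operator of range $R$ at $z$* is a finite sum
$$\mathcal O=\sum_u w_uP_u,\qquad \sum_uE_uw_u=0 .$$
Here $u\in B(z,R)$, and $w_u$ is a complex function of $\Gamma$ and of the edge configuration in this disc. Put
$$M=\sum_uE_u|w_u|,\qquad \mathcal M=(\mathbf EM^2)^{1/2},\qquad \mathcal O(F_G)=\sum_uE_u[w_u\tau^J].$$
We define $\mathcal O(\overline F_G)$ in the same way with $\tau^{-J}$. The basic example is $P_{u(z')}-P_{u(z)}$, which gives an increment of $F_G$.

Under $P_u$, the edges outside $B(z,2R)$ are independent of those in $B(z,R)$, and their law does not depend on $u$. So $\mathcal O$ gives zero mass to every event determined outside $B(z,2R)$.

### 4.2 Decomposition

Fix $\rho\ge100$. Follow every strand entering $B(z,\rho R)$ until it leaves again or reaches $B(z,4R)$. Call $\sigma$ the revealed data, and $N$ the number of strands reaching $B(z,4R)$. This number is odd. Given $\sigma$ and the outside, the unrevealed edges again form a defect ensemble.

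If $N=3$, the unrevealed graph is an extension $G_\sigma$ whose terminals are the three tips. Let $K\in\mathbb Z/3$ be the tip joined to the defect. An operator $wP_{u(z)}$ is *chiral* if $w=0$ unless $N=3$, and
$$E_{u(z)}[w\mathbf 1_{K=k}\mid\sigma]=p(\sigma)\tau^k\qquad(k\in\mathbb Z/3)$$
for some function $p$. Its complex conjugate is *antichiral*.

**A chiral operator vanishes on $F_G$.** Indeed, condition on $\sigma$ and the outside. Either $J$ is already determined, or the three tips are joined to the three terminals and $J-K$ is determined. In the first case we get a multiple of $\sum\tau^k=0$, and in the second a multiple of $\sum\tau^{2k}=0$.

**Lemma 3.** *On all $F_G$ and $\overline F_G$, the operator $\mathcal O$ acts as the sum of three operators of range $\rho R$:*

- *a chiral operator with $|w|\le CM$;*
- *an antichiral operator with $|w|\le CM$, whose coefficient is $\frac13\mathcal O(F_{G_\sigma})$;*
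- *the remainder $\mathcal O\mathbf 1_{N\ge5}$, whose norm is at most $C\rho^{-1-c}\mathcal M$.*

*Proof.* The bound on the remainder follows from (2), from the independence of separated regions, and from the comparison in Appendix B.4. On $\{N=1\}$, the outside and $\sigma$ determine $J$, so this event contributes nothing.

On $\{N=3\}$ put $v_k=\sum_uE_u[w_u\mathbf 1_{K=k}\mid\sigma]$. Since $\sum v_k=0$, we can write
$$v_k=p\tau^k+q\tau^{-k},\qquad 3q=\mathcal O(F_{G_\sigma}).$$
Put $\pi_k=P_{u(z)}(K=k\mid\sigma)$. The weights $p\tau^K/\pi_K$ and $q\tau^{-K}/\pi_K$ give the decomposition. It remains to show that
$$|v_i|\le CM\pi_k\quad\text{for all }i,k.$$

Continue the strand from tip $k$ until it reaches $B(z,2R)$ or another tip. Let $h_k$ be the probability of the first outcome. In the second outcome $K$ is determined, so $|v_i|\le Mh_k$.

In the first outcome, add modulo two a path inside $B(z,2R)$ from the new tip to $u(z)$. This leaves a single interface, between the other two tips. The cells on both sides of the explored strand now have the same color, and the other cells are independent. With probability at least $c$, a circuit of that color in $B(z,4R)\setminus B(z,2R)$ keeps the interface out of $B(z,2R)$. In that case $K=k$. Hence $\pi_k\ge ch_k$. ∎

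### 4.3 Orthogonality

A *chiral family* consists of translates $w_iP_{u_i}$ of one chiral operator, centered at the points $z_i$ of $b\mathbb T$, with range at most $b/10$. We assume $|w_i|\le M_i$, where $M_i$ depends only on $\Gamma$ within that range, and we now write $\mathcal M^2=\mathbf EM_i^2$. The disc $B(z_i,b/10)$ is called *block $i$*.

For a label $\Lambda=(L,C)$ and a point $v\in C$ away from block $i$, set
$$\Psi_i(\Lambda,v)=b\,\mathbf 1\{u_i\in C,\ L\text{ crosses the annulus of }w_i\}\;E_{u_i,v}[w_i\mid L].$$
Here the annulus of $w_i$ is the one used to define $\sigma$. Let $\Psi_i(\Lambda)$ be the value for a point $v$ of $C$ farthest from $z_i$, and $0$ if $C\subset B(z_i,b/5)$. If $C$ is unbounded, take $v$ far outside $L$. Put
$$\Psi_\Lambda(f)=\sum_if(z_i)\Psi_i(\Lambda).$$

When $\Psi_i\ne0$, a shortest path in the block from $u_i$ to $L$ ends at a tag. We choose one by a fixed rule and call it the *tag of block $i$*.

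Let $v_j$ be a point of terminal $j$. By (4),
$$b\,E_{u_i}[w_i\tau^{\pm J}]=\sum_j\tau^{\pm j}E^j\Psi_i(\Lambda_j,v_j). \tag{5}$$
Loops which do not cross the annulus contribute nothing to the left side, because $w_i$ has mean zero given $\sigma$ and the outside.

For $i\neq j$ we have the orthogonality relation
$$E_\Gamma\sum_\Lambda\Psi_i(\Lambda,u_j)\overline{\Psi_j(\Lambda,u_i)}=0. \tag{6}$$
To see this, note that under $P_{u_i,u_j}$ the two blocks are independent given $L$. By (4), the left side is $b^2E_{u_i,u_j}[w_i\overline w_jn]$, where $n$ counts the loops crossing both annuli.

Condition on $\sigma_i$, $\sigma_j$ and the outside. If only one strand joins the two blocks, then $n=0$. If three do, they reverse the cyclic order, so $n=\mathbf 1\{K_i+K_j=k_0\}$ for some $k_0$. The conditional expectation is then a multiple of $\sum_k\tau^{2k}=0$. This is the computation made in [O1] for single triangles.

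Because $\Psi_i(\Lambda,v)$ depends on $v$, relation (6) is not yet an orthogonality of vectors. The next proposition removes this difficulty.

**Proposition 4.** *Let $W$ be a square of side $t\ge b$, and let $f$ be deterministic, supported in $W$, with $|f|\le1$.*

*(i) In every extension of $\Gamma\cap5W$,*
$$\mathbf E\sum_\Lambda|\Psi_\Lambda(f)|^2\le C\mathcal M^2t^2 .$$

*(ii) There is a variable $Y(W)$, determined by $f$ and the configuration in $5W$, with $\mathbf EY(W)\le C\mathcal Mt$, such that in every extension and for all outside colors*
$$\sum_\Lambda\Big|\sum_i\theta_i(\Lambda)f(z_i)\Psi_i(\Lambda,v_i)\Big|\le Y(W).$$
*The sum runs over the labels for which $L$ and $C$ leave $5W$. The points $v_i\in C$ are arbitrary, at distance at least $3t/2$ from $z_i$. The coefficients satisfy $|\theta_i|\le1$, and depend only on which passage through $5W$, of $L$ or of the rim, contains the tag of block $i$.*

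*Proof.* Let $B(R)$ be the supremum of $t^{-2}\mathbf E\sum|\Psi_\Lambda(f)|^2$ over all $W$, $f$ and extensions with $t\le R$. It is finite.

*Construction of $Y$.* Fix a large dyadic number $k$. If $t\le kb$, take $Y=b\sum M_iN_i$, where $N_i$ counts the strands crossing the annulus of $w_i$. We use the same definition for squares smaller than $b$.

Otherwise divide $W$ into $k^2$ squares $W'$, and consider around each the annulus with radii $10t/k$ and $t$. If it is not clean, let $W'$ contribute $Y(W')$.

If it is clean, Lemma 2 shows that at most one label of each color contributes in $W'$, and that $\theta$ is constant on its blocks there. Its sum over $W'$ does not depend on the outside or on the $v_i$. Let $W'$ contribute the absolute values of these two sums. By Lemma 2(iii), each is a value $|\Psi_\Lambda(f\mathbf 1_{W'})|$ in a fixed extension, with conditional probability at least $1/2$. Its mean is therefore at most $C\sqrt{B(t)}\,t/k$.

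The variable $Y(W')$ is independent of the annulus around $W'$. By (3), the supremum $y(t)$ of $\mathbf EY$ satisfies
$$y(t)\le C_k\,t\sqrt{B(t)}+Ck^{1-c}y(t/k).$$
For large $k$ this gives $y(t)\le Ct(\mathcal M+\sqrt{B(t)})$.

*Bound on $B$.* Expand $\sum_\Lambda|\Psi_\Lambda(f)|^2$ for a square of side $R$. By (1), pairs of blocks within distance $Cb$ contribute at most $C\mathcal M^2R^2$. Group the other pairs into pairs of dyadic squares $W_1,W_2$ of equal side $t$, at distance between $10t$ and $100t$. There are $O(R^2/t^2)$ such pairs for each $t$.

For $z_i\in W_1$ and $z_j\in W_2$, put $e_i=\Psi_i(\Lambda,u_j)-\Psi_i(\Lambda)$, and define $e_j$ symmetrically. When $u_i,u_j\in C$,
$$\Psi_i(\Lambda,u_j)\overline{\Psi_j(\Lambda,u_i)}-\Psi_i(\Lambda)\overline{\Psi_j(\Lambda)}=e_i\,\overline{\Psi_j(\Lambda,u_i)}+\Psi_i(\Lambda)\,\overline{e_j}.$$
The first product sums to zero in mean, by (6).

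By Lemma 2, $e_i=0$ if the annulus $(z_i;b,t)$ is clean. Moreover, $e_i$ is unchanged when $u_j$ moves along a path of $C$ avoiding block $i$. So it depends on $j$ only through the passage of the rim containing the tag of block $j$. Part (ii) now bounds the sum of the first term on the right, over $j$ and $\Lambda$, by
$$2bM_i\,\mathbf 1\{(z_i;b,t)\text{ is not clean}\}\,Y(W_2).$$
The three random factors are independent. By (3), the sum over $i$ has mean at most $C\mathcal M\,t\,(b/t)^cy(t)$. The second term is symmetric.

Summing over dyadic $t$ gives $B(R)\le C\mathcal M^2+C\mathcal M\sqrt{B(R)}$. Hence $B(R)\le C\mathcal M^2$, which proves both parts. ∎

**Corollary 5.** *Let $(\mathcal O_z)_{z\in a\mathbb T}$ be translates of an operator of range $R\ge a$. Let $|f|\le1$ be supported in $B(0,1)$. For every extension of $\Gamma\cap B(0,100)$ with terminals,*
$$\mathbf E\Big|a^2\sum_zf(z)\,\mathcal O_z(F_G)\Big|\le C\mathcal MR .$$

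*Proof.* For a chiral or antichiral operator, split $a\mathbb T$ into sublattices of spacing $b\asymp R$, and use (5) and Proposition 4(ii).

In general, fix $\rho$ so that the factor $C\rho^{-1-c}$ in Lemma 3 is at most $1/(2\rho)$. Apply the lemma repeatedly to the remainder. After $k$ steps the remainder has range $\rho^kR$ and norm at most $(2\rho)^{-k}\mathcal M$, so the next step contributes at most $C2^{-k}\mathcal MR$. Stop when the range is a small constant, and bound the last remainder by its norm. ∎

## 5 Chiral sums measure displacement

In this section we consider chiral families with $M_i$ bounded by a constant and $b$ a constant multiple of $r$.

### 5.1 Closed rims

Fix $\eta>0$. Let $p(s)$ be the probability that some whole-plane label, of size at least $\eta s$ and with rim in $B(0,s/\eta)$, has $|\Psi_\Lambda(1)|>\eta s$.

Apply Proposition 4(i) with $f=1$ on the unit disc, in the extension $\Gamma\cap B(0,1/r)$. With probability $1-O(r^c)$, its loops near the origin are those of the plane. The unit disc contains about $s^{-2}$ translates of $B(0,s/\eta)$. Each label is counted a bounded number of times over all dyadic $s$. Therefore
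$$\sum_{s\text{ dyadic},\ r^{2/3}\le s\le r^{1/3}}p(s)\le C_\eta .$$
The number of terms tends to infinity. Given countably many families, we can thus choose $s=s_n$ in this range such that $p(s)\to0$ for every family and every $\eta$.

**For the rest of Section 5 we take $s$ as the unit of length.** Then $b\to0$, and all the preceding estimates remain valid. The goal is the following statement.

**Proposition 6.** *Along a subsequence, each of the families has coefficients $\alpha,\beta\in\mathbb C$ with the following property. For every smooth $f$ supported in $B(0,1)$, and every choice of extensions of $\Gamma\cap B(0,100)$ with terminals,*
$$b\sum_if(z_i)E_{u_i}[w_i\tau^{\pm J}]-2i\int(\alpha\bar\partial f-\beta\partial f)(z)\,E_{u(z)}\tau^{\pm J}\,d^2z\longrightarrow0$$
*in probability.*

The number of labels of size at least $\omega$ in a bounded region is tight. Indeed, such a rim meets at least $c\omega/t$ squares of side $t$. By (3), on average only $O_\omega(t^{-1+c})$ of the squares in the region are surrounded by an unclean annulus with radii $10t$ and $\omega/4$. By Lemma 2, each remaining square meets at most two of these labels.

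Consequently, if $\omega=\omega_n\to0$ slowly enough, then in every bounded region
$$\sum_{\operatorname{size}\Lambda\ge\omega}|\Psi_\Lambda(1)|\to0\quad\text{in probability}, \tag{7}$$
where the sum is over the labels whose rim lies in the region. We take $\omega$ larger than every positive power of $b$.

### 5.2 Sums along strands

Orient strands with black on the left. For a strand $\gamma$ of a loop $L$ and a region $E$, let $\Xi(\gamma;E)$ be the sum of $\Psi_i(\Lambda)$ over

- the black labels $\Lambda$ of $L$ of size at least $\omega$, and
- the blocks $i$ centered in $E$ whose tag lies on $\gamma$.

We omit $E$ when it is the whole plane. The sum $\Xi$ is additive along strands. By (7) it is $o(1)$ on closed loops.

For macroscopic loops, $\Xi$ is also local up to a total error $o(1)$. Put $\omega'=\omega^\theta$ with $\theta>0$ small, and discard two kinds of blocks.

- Discard the blocks whose annulus $(z_i;b,\omega/10)$ is not clean. Their total contribution has mean $O(b^c\omega^{-1-c})$.
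- Discard the squares $V$ of side $\omega$ with four strands from $100V$ to distance $\omega'$. By (2) and Proposition 4(ii), their total contribution has mean $O(\omega^c\omega'^{-1-c})$.

In each remaining square, the trace of $L$ in $100V$ is determined within distance $\omega'$. Hence so are the size condition and, by Lemma 2, the value of $\Psi_i$. We use this local version of $\Xi$ when independence is needed. It is the same in all extensions.

**Lemma 7.** *For each dyadic square $W$ of side $t$ there is a variable $Y^*(W)$, determined in $5W$, with $\mathbf EY^*(W)\le Ct$, and with the following property. For any union $\mathcal S$ of passages through $5W$ of loops leaving $5W$,*
$$|\Xi(\mathcal S;W)|\le Y^*(W)+\text{error}.$$
*The errors, summed over disjoint squares, are bounded by the sum in (7).*

*Proof.* For labels of size at least $t/10$, apply Proposition 4(ii) in squares of side about $t/1000$.

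Consider a label of dyadic size $t'<t/10$. If all its blocks lie in $W$ and on one passage, it contributes $\Psi_\Lambda(1)$ or nothing. These are the errors. Otherwise one of two things happens.

- The label is within $Ct'$ of $\partial W$, and a strand runs from it to distance $t$.
- The label touches two passages, and four strands run from it to distance $t$.

Add $Y(W')$ for the squares $W'$ of side about $t'/100$ near which one of these events occurs. By (1), (2) and independence, the mean is at most
$$C\sum_{t'}t'\Big[\frac t{t'}\Big(\frac{t'}t\Big)^c+\Big(\frac t{t'}\Big)^2\Big(\frac{t'}t\Big)^{1+c}\Big]\le Ct .\qquad∎$$

We shall use the following consequence. Fix a square grid and a number $d>0$. Cover the $\eta$-neighborhood of the grid lines, in a bounded region, by dyadic Whitney squares $W$ of side at most $\eta$, with $5W$ disjoint from the lines. Sum $Y^*(W)$ over the squares joined to distance $d$ by a strand, and call the result $S(\eta)$. Add to it the trivial bound for blocks within $Cb$ of the lines, with the same strand condition. By (1),
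$$\mathbf ES(\eta)\le C\sum_{t\le\eta}t^{-1}\,t^c\,t\le C\eta^c, \tag{8}$$
with $C$ depending on the grid and on $d$.

Up to $o(1)$, $S(\eta)$ bounds the contribution of this neighborhood to $\Xi$, for any union of passages of large loops through grid squares. With $Y$ in place of $Y^*$, it also bounds the contribution to $\Psi_\Lambda$ of any union of passages of a large rim.

### 5.3 Gluing

Let $\epsilon$ be small and dyadic. In all statements below, $n\to\infty$ before $\epsilon\to0$. For a point $x$ of the $\epsilon$-grid, let $Q_x$ be the square of side $16\epsilon$ centered at $x$.

To an oriented axis-parallel segment $[x,y]$ we attach a *tube* of width $\epsilon/10$, which stops at distance $\epsilon/2$ from $x$ and $y$. Cover its left third by overlapping boxes of size comparable to $\epsilon$, and do the same for its right third. Let $\mathcal L$ be the event that the boxes outside $Q_x\cup Q_y$ are crossed in both directions, by black paths on the left and by white paths on the right.

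Give each strand $\gamma$ crossing the tube from $x$ to $y$ the weight $\mathbf 1_{\mathcal L}/P_\Gamma(\mathcal L)$. Its *value* is $\Xi(\gamma;(Q_x\cup Q_y)^c)$. These weights have two properties.

- Their total mean is at least $c$. Indeed, by Harris' inequality, completing the two lanes up to the ends costs a constant factor.
- Their total has conditional mean at most $C$, given the configuration outside the tube and in any one region of diameter $O(\epsilon)$. To see this, bound the number of crossing strands by the number crossing a short stretch away from that region. Dropping the boxes near the region and the stretch from $\mathcal L$ again costs a constant factor.

By Lemma 7, the value has weighted first moment at most $C|y-x|$. We pass to a subsequence along which the weighted laws of the values converge for all these countably many tubes. They are invariant under translations.

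Now take a simple closed axis-parallel polygon with vertices $x_a$ and a bounded number of sides. Suppose that its side lengths, and the distances between non-adjacent sides, are bounded below. Its tubes are at positive distance from each other, hence independent. Choose a strand $\gamma_a$ in each, with the product weight. Join these strands inside the discs $B(x_a,\epsilon)$ to form an auxiliary Jordan curve.

Condition on $\Gamma$, on the strands, and on all colors outside the annuli $B(x_a,2\epsilon)\setminus B(x_a,\epsilon)$. This determines the weights and the values. The cells of the annuli not adjacent to the strands are still independent and fair. So with probability at least $c$, each annulus contains two circuits:

- one whose cells on the left of the Jordan curve are all black;
- one whose cells on the right of the Jordan curve are all white.

On this event no further strand can cross an annulus. The $\gamma_a$ then belong to a single loop, the rest of which lies in the discs $B(x_a,2\epsilon)$. By (7) and Lemma 7,
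$$\Big|\sum_a\operatorname{value}(\gamma_a)\Big|\le\sum_aY^*(Q_{x_a})+o(1). \tag{9}$$
The sum on the right has weighted mean $O(\epsilon)$.

**Lemma 8.** *There is a real-linear map $A(z)=\alpha z+\beta\bar z$ such that, along a sequence $\epsilon\to0$, the value of the tube $[x,y]$ concentrates at $A(y-x)$. This is uniform for lengths in compact subsets of $(0,\infty)$.*

*Proof.* For each side of a polygon, choose a set of values whose mass is bounded below independently of $\epsilon$. By (9), these sets contain points whose sum tends to zero with $\epsilon$.

The laws are tight, so the sets can be chosen with arbitrarily small diameter. Changing the set of one side only shows that each law concentrates near a single point. Call this point $a_\epsilon(e,t)$, where $e$ is the direction and $t$ the length.

Compare a rectangle with the same rectangle in which one side is subdivided. This shows that $a_\epsilon(e,\cdot)$ is asymptotically additive. Together with the bound $|a_\epsilon(e,t)|\le Ct$, this gives locally uniform subsequential convergence to a function $t\,a(e)$. Finally, the vanishing of the sum around all rectangles gives $a(-e)=-a(e)$. ∎

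Write $\Delta\gamma$ for the displacement from the beginning of $\gamma$ to its end.

**Lemma 9.** *Let $O$ be a small dyadic square and $\eta>0$. Consider the passages $\gamma$ through $O$, of loops of diameter at least $1$, which reach distance $\eta$ from $\partial O$. Then $\max|\Xi(\gamma)-A(\Delta\gamma)|\to0$ in probability.*

*Proof.* If the two ends of $\gamma$ are within distance $t_0$, four strands leave a disc of radius $t_0$ centered on $\partial O$ and reach distance $\eta/2$. By (2), this has probability $O(t_0^c)$. By (1), so does the event that an end is within $t_0$ of a corner. We exclude both cases.

Let $x,y$ be points of the $\epsilon$-grid on $\partial O$ closest to the ends of $\gamma$. Define the value of $\gamma$ as for tubes. By (8), it differs from $\Xi(\gamma)$ by a quantity that tends to zero with $\epsilon$. Fix $\eta'>0$, and let $\mu_{xy}$ be the expected number of passages from $x$ to $y$ whose value differs from $A(y-x)$ by more than $\eta'$.

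Close up from $y$ to $x$ by a polygonal line outside $O$, and give each side its tube. Require the value of every tube to be close to $A$ of its displacement. By Lemma 8 this costs a constant factor. Given a passage $\gamma$, the cells not adjacent to it are independent and fair, so the gluing argument applies unchanged. On a set of weight at least $c\mu_{xy}$, (9) forces $\sum_aY^*(Q_{x_a})\ge\eta'/2$.

Sum over $x$ and $y$, and integrate out the tubes. The junctions away from $O$ contribute $O(\epsilon)$ to the weighted mean of $\sum_aY^*(Q_{x_a})$. The two junctions on $\partial O$ contribute at most
$$C\sum_x\mathbf E\big[Y^*(Q_x)\,N(x;100\epsilon,\eta/2)\big]\le C\epsilon^{-1}\cdot\epsilon\cdot(\epsilon/\eta)^c .$$
Hence $\sum_{x,y}\mu_{xy}\to0$. ∎

### 5.4 From strands to rims

Fix a grid of small dyadic mesh $h$. We first claim that
$$\Xi(\gamma)=A(\Delta\gamma)+o(1)\quad\text{in probability}, \tag{10}$$
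uniformly over the strands $\gamma\subset B(0,5)$, of loops of diameter at least $1$, whose ends are within $b$ of the grid lines.

Cut $\gamma$ into passages through grid squares. Call a passage *deep* if it reaches distance $\eta$ from the lines. The number of deep passages is tight, and Lemma 9 applies to them. The other passages contribute at most $S(\eta)+o(1)$ to $\Xi$.

It remains to bound the displacements of the runs between deep passages. Cover the lines by squares $V$ of side $\eta$. The displacement of a run is at most $C\eta$ times the number of squares it comes near. Apart from the last run, each run coming near $V$, together with the next deep passage, contains a strand of diameter $c\eta$ near $V$. By (1), the number of such runs has bounded mean, and $V$ is approached by a large loop with probability $O(\eta^c)$. These two bounds concern separated regions. So the total displacement of the runs has mean $O(\eta^c)$. Letting $\eta\to0$ proves (10).

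*Proof of Proposition 6.* By (3) and Lemma 2, we may replace $\Psi_i(\Lambda_j,v_j)$ by $\Psi_i(\Lambda_j)$ in (5), with total error $o(1)$ in $L^1$. By Proposition 4(i), $\Psi_{\Lambda_j}(f)$ is bounded in $L^2$. It is therefore enough to prove that, for $\Lambda=\Lambda_j=(L,C)$,
$$\Psi_\Lambda(f)-2i\int\mathbf 1\{u(z)\in C\}\,(\alpha\bar\partial f-\beta\partial f)\,d^2z\to0 \tag{11}$$
in probability.

Replace $f$ in the first term by a function equal to a constant $f_O$ on each square $O$ of the $h$-grid. By Proposition 4(i), the error is $O(h)$ in $L^2$.

Let $\Delta_O$ be the total displacement of the passages of the rim through $O$. It equals $-\int dz$ over the part of $\partial O$ lying on the left of the rim, so $|\Delta_O|\le Ch$. By Stokes' formula, $\sum_Of_OA(\Delta_O)$ approximates the second term of (11). The error is bounded by $Ch$ plus a constant times the area of the squares meeting the rim, which has mean $O(h^c)$.

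It now suffices to compare $\Psi_\Lambda(\mathbf 1_O)$ with $A(\Delta_O)$. The squares with four strands from $6O$ to distance $1$ contribute a total of mean $O(h^{-2}h^{1+c}h)=O(h^c)$, so we discard them. In any other square, the part of $L$ between two tags in $O$ stays in $B(0,5)$.

Consider first the passages of the rim through $O$ that stay within $\eta$ of $\partial O$. Their contribution to $\Psi_\Lambda$ is controlled by (8). Nested passages have alternating orientations, so their total displacement is at most the length of the part of $\partial O$ within $C\eta$ of the rim. Both quantities have mean $O(\eta^c)$.

The number of remaining passages is tight. For each of them, let $\gamma$ be the strand of $L$ between its first and last tags. Since tags do not interlace, any other black label with a tag on $\gamma$ has all its tags there, and is a pocket enclosed by $\gamma$ and one cell. These pockets are also labels of the whole-plane configuration, so (7) applies to them.

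Thus the sum of $\Psi_i(\Lambda)$ along the passage is $\Xi(\gamma)+o(1)$. By (10), this is $A(\Delta\gamma)+o(1)$. Letting $n\to\infty$, then $\eta\to0$, then $h\to0$ proves (11). ∎

## 6 The infrared limit

We return to the original unit of length.

### 6.1 Boundary values

Let $\Omega_n$ be simply connected unions of cells, or of free cells in $D$, with three terminals on the boundary. Suppose that they converge in the Carathéodory sense to a bounded domain with three distinct marked prime ends. Let $F_n$ be their observables.

The following argument is standard [Sm, KS]. On the arc opposite to terminal $j$, planarity gives $P_u(J=j)=0$. The other two probabilities there are crossing probabilities.

If the rim of $\Lambda_j$ separates two points, it crosses any path joining them. From there, the two halves of the rim and the white side of $L$ give monochromatic paths of cells to all three arcs.

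Suppose the two points are close in the uniformizing coordinate. By the length–area lemma, they are then cut off from the center, and from one of the three arcs, by a circuit or crosscut of small Euclidean diameter. By Beurling's estimate, the path from this cut to that arc has diameter bounded below. Proposition 1(c), or (1) in the whole plane, makes this event unlikely.

So the $F_n$ are asymptotically equicontinuous on the closed uniformizing disc. Every limit maps the three arcs into the three sides of the triangle with vertices $1,\tau,\tau^2$, with winding number one. If the limit is holomorphic, the argument principle identifies it with the conformal map onto the triangle. Its boundary values then give Cardy's formula.

### 6.2 Holomorphicity

**Proposition 10.** *For smooth $f$ supported in $B(0,1)$,*
$$\sup_G\Big|\int F_G\,\bar\partial f\,\Big|\to0\quad\text{in probability},$$
*where the supremum is over all extensions of $\Gamma\cap B(0,100)$ with terminals.*

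Extensions may depend on $\Gamma$, so a statement proved for every choice of extensions holds for the supremum. By translation and scaling, the proposition applies in any disc.

*Proof.* **An equation at the scale $s$.** Start from the operators $P_{u(z+re)}-P_{u(z)}$, where $z\in r\mathbb T$ and $e$ is one of the two axis directions. Decompose them repeatedly as in Corollary 5. Splitting into sublattices, and conjugating the antichiral terms, we obtain countably many chiral families. Choose $s$ for these families as in Section 5.1, and use it as the unit of length.

Suppose that one family has $(\alpha,\beta)\neq(0,0)$. Chiral operators vanish on $F_G$, so Proposition 6 gives
$$\sup_G\Big|\int F_G\,\mathcal Df\,\Big|\to0,\qquad\mathcal D=\alpha\bar\partial-\beta\partial . \tag{12}$$

Suppose instead that all the coefficients vanish. Then each fixed step of the decomposition contributes $o(1)$ to $\int F_G\,\partial_ef$. By Corollary 5, the remainder after $k$ steps contributes at most $C2^{-k}$ in mean. So $\int F_G\,\partial_ef\to0$ for both directions $e$, and (12) holds for any $\mathcal D$.

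In both cases, (12) holds at the scale $s$ for some nonzero operator $\mathcal D$.

**The same equation at the scale $1$.** Let $\chi$ be smooth and supported in $B(0,1)$, such that its translates by $\frac18\mathbb T$ form a partition of unity reproducing affine functions. For $z\in\frac s8\mathbb T$, define
$$\mathcal O_z=s^{-2}\int(\mathcal D\chi)\big((x-z)/s\big)\,P_{u(x)}\,d^2x .$$
This is an operator with bounded norm, to which we assign the range $100s$. Moreover,
$$\int F_G\,\mathcal Df=s\sum_zf(z)\,\mathcal O_z(F_G)+o(1).$$

Apply Lemma 3 once, with a large fixed ratio $\rho_1$, and bound the three terms.

- The chiral term vanishes on $F_G$.
- The coefficient of the antichiral term is $\frac13\mathcal O_z(F_{G_\sigma})$. It is bounded, and it tends to zero in probability by (12), uniformly in $\sigma$. So the norm $\mathcal M$ of this term, in the sense of Section 4.1, tends to zero. By Corollary 5 it contributes $o(1)$.
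- By Corollary 5, the remainder contributes at most $C\rho_1\cdot\rho_1^{-1-c}$ in mean.

Letting $\rho_1\to\infty$ proves (12) at the scale $1$.

**Rotation.** The law of $\Gamma$ is invariant under rotation by $\pi/3$. So (12) also holds for $e^{i\pi/3}\alpha\bar\partial-e^{-i\pi/3}\beta\partial$, and hence for $\alpha\bar\partial$ and $\beta\partial$ separately.

If $\beta\ne0$, the limit of the observable in a disc is antiholomorphic. This is incompatible with the winding number found in Section 6.1. Thus $\beta=0$ and $\alpha\ne0$. ∎

Proposition 10 and Section 6.1 give Cardy's formula for crossings by cells, conditionally on $\Gamma$. A crossing by positive vertices can be compared with crossings by cells of slightly easier and slightly harder quadrilaterals. This proves Theorem 2(ii).

### 6.3 The source of the Loewner equation

Work in the half-plane coordinate. Let $g_t$ be the Loewner maps of the lattice interface and $\xi_t$ its source. Stop the interface when it leaves a fixed half-disc, and choose real points $y<0<x$ far outside this half-disc.

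Consider the event that a black path of free cells joins the boundary arc $(y,0)$ to the arc $(x,\infty)$. Its conditional probability, given $\Gamma$ and the interface up to time $t$, is a martingale. It is also a crossing probability for the independent colors of the unexplored free cells.

The possible slit domains form a precompact family in the Carathéodory topology. By Proposition 1(a), replacing them by unions of cells does not change their limits. Propositions 1 and 10 and Section 6.1 therefore show that, with probability tending to one, this martingale is uniformly close to
$$\Phi\Big(\frac{\xi_t-Y_t}{X_t-Y_t}\Big),\qquad X_t=g_t(x),\quad Y_t=g_t(y).$$
Here $\Phi$ is Cardy's function, with $\Phi'(v)$ proportional to $(v(1-v))^{-2/3}$.

Consider the successive lattice stopping times at which $t$ has increased by $\epsilon^2$ or $\xi$ has changed by $\epsilon$. A single lattice step changes both by $o(1)$. By the Loewner equation, the increment of $\Phi$ between two such times is
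$$\frac{\Phi'}{X-Y}\Big[\Delta\xi-\frac13\Big(\frac1{\xi-Y}-\frac1{X-\xi}\Big)\big((\Delta\xi)^2-6\Delta t\big)\Big]+O(\epsilon^3).$$
Use two pairs $(x,y)$ for which the inner coefficients are different. The conditional means then satisfy
$$E[\Delta\xi]=O(\epsilon^3),\qquad E[(\Delta\xi)^2-6\Delta t]=O(\epsilon^3).$$
By the Skorokhod embedding argument of [LSW, Section 3.3], these two estimates imply that the stopped source converges to $\sqrt6\,B$. The half-disc was arbitrary. This proves Theorem 2(i), and with it Theorem 1. ∎

## A Estimates for the massive field

In this appendix the unit of length is $1/m$, and the mesh is at most $1/100$. All constants are uniform in the mesh. The field may have prescribed values in $[-\lambda,\lambda]$ on some set of vertices.

We use the following extension of Lupu's coupling [ALS, Section 2]. Suppose the prescribed values on a set $S$ are nonnegative. Take the loop soup in the complement of $S$, and add independent Poisson excursions from $x\in S$ to $y\in S$, with intensity $\frac12\varphi(x)\varphi(y)e_{xy}$. Here $e_{xy}$ is the excursion measure. The clusters containing an excursion are positive, and the others have independent fair signs. The mass is included by treating the cemetery as a boundary vertex with value zero.

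### A.1 Mixing

Let $E\subset B(0,L)$, and condition on the field outside the $t$-neighborhood of $E$. Inside this neighborhood, the conditioning adds a massive harmonic function $h$ to a field with zero outer boundary values.

The killed walk travels distance $t$ with probability at most $Ce^{-ct}$. Hence $\mathbf Eh^2\le Ce^{-ct}$ within distance $2$ of $E$. Multiply $h$ by a cutoff equal to $1$ on $E$. By Caccioppoli's inequality, the product has mean energy at most $CL^2e^{-ct}$.

The Cameron–Martin formula now shows that, up to $CLe^{-ct}$ in total variation, the field on $E$ is independent of the field at distance $t$. The same bound shows that it does not feel the prescribed values at that distance.

### A.2 Cluster sizes

In the whole plane, let $\varsigma_z$ be the sign of the outermost circuit of constant sign in $B(z,3)\setminus B(z,1)$, for the field extended to the edges. Put $\varsigma_z=0$ if there is no such circuit.

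Then $\mathbf E\varsigma_0\varsigma_z$ is the probability that both circuits exist and belong to one cluster. A single loop of the soup provides such a circuit with probability at least $c$. By Harris' inequality for the soup, and then A.1,
$$c^2\,\mathbf P\big(\text{a cluster joins }B(0,1)\text{ to }B(z,1)\big)\le\mathbf E\varsigma_0\varsigma_z\le Ce^{-c|z|}.$$

In $D$, given the frozen clusters, the others come from a soup in a smaller domain, so they obey the same bound. Near an interior point of the black arc, A.1 lets us replace all boundary values by $+\lambda$. The negative clusters there are then soup clusters, hence small. The same applies to the white arc. Together with A.1, this proves Proposition 1(a).

### A.3 Annealed crossings

The whole-plane signs are positively associated and invariant under the symmetries of the lattice. By self-duality, a rhombus is crossed with probability $1/2$.

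The Russo–Seymour–Welsh theorem of [KT], in its triangular-lattice form used in [TV], applies to such measures with universal constants. It gives a lower bound on $\mathbf P(\text{black crossing})$ for rectangles of any bounded aspect ratio.

### A.4 The number of crossing interfaces

**Lemma A.** *Let $Q$ be a rectangle of width $L\ge L_0$ and comparable height, in any orientation. Let $Q^+$ be $Q$ doubled to the right. Consider the interfaces crossing $Q$ from bottom to top that have no prescribed vertex on their right in $Q^+$. Their expected number is at most $C$.*

*Proof.* Fix such a path $\gamma$. Condition on the event that its right neighbors $S$ are positive and its left neighbors are negative. We show that, with probability at least $c$, a positive path to the right of $\gamma$ joins $S$ to the right side of $Q$. Then $\gamma$ is the last crossing interface. Summing over $\gamma$, and exchanging the signs, gives the lemma.

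*Values along $\gamma$.* We follow [SS1, Lemma 3.1]. Let $H$ be the maximum of the conditional mean of $e^{|\varphi(x)|}$ over the neighbors $x$ of $\gamma$.

Take a vertex adjacent to such an $x$. Given the values along $\gamma$, the field there has bounded variance, and its mean is an average of conditioned values. So its exponential moment is at most $C(H+1)$.

Given all other values, $\varphi(x)$ is a Gaussian variable conditioned on its sign, and one of its six neighbors has the opposite sign. Hölder's inequality gives $H\le C(H+1)^{5/6}$, so $H\le C$. The same Gaussian description then gives $P(|\varphi(x)|<\epsilon)\le C\epsilon$.

*Reduction to positive boundary values.* Condition on the values along $\gamma$. We work to the right of $\gamma$, at distance at least $cL$ from $\partial Q^+$. By A.1, with an error tending to zero as $L\to\infty$, we may keep only the values on $S$. We can then use the coupling with loops and excursions. With high probability, all relevant soup clusters and excursions have diameter much smaller than $L$.

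Give fair signs to the clusters of the soup in the complement of $S$. Consider the positive paths in the middle third of $Q^+$, to the right of $\gamma$, that start from the vertical line at abscissa $3L/2$. Let $K$ be the union of the clusters that meet these paths or are adjacent to them. If an excursion hits $K$, we obtain the required positive path.

Put $\nu=\sum_{x,y}e_{xy}(\text{hits }K)$. The set $K$ is independent of the values on $S$. By the lower tail bound above and Markov's inequality, an excursion hits $K$ with probability at least $c\,\mathbf E\min(1,\nu)$.

*Comparison with the whole plane.* Add to the soup the loops that hit $S$, and resample the signs of the clusters they touch. This produces the whole-plane signs. By A.3, a positive path crosses the middle third with probability at least $c$. Follow it from the right. Either $K$ comes within distance $1$ of $S$, or an added loop hits $K$.

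In the first case $\nu\ge c$. Indeed, $K$ and $S$ are connected sets of large diameter that come within distance $1$, so the conductance between them near that point is bounded below.

Otherwise, let $\mu$ be the mass of the loops hitting both $S$ and $K$, and let $G^{[m]}$ be the whole-plane Green function. Every such loop contains an excursion hitting $K$, so
$$\mu\le\sum_{x,y}G^{[m]}(x,y)\,e_{xy}(\text{hits }K).$$
Follow the excursion backwards from its first visit to $K$, and forwards from its last visit. Stop at the first points $u$ and $v$ within distance $1/4$ of $S$.

From each of these points, the walk hits $S$ before $K$ with probability at least $c$. The mean of $G^{[m]}$ at the two hitting points is at most $\max_{y\in S}G^{[m]}(u,y)\le C$, by superharmonicity. Thus $\mu\le C\nu$.

Combining the two cases gives $c\le C\,\mathbf E\min(1,\nu)$, as required. ∎

An interface crossing an annulus must cross one of a bounded number of smaller rectangles. Near the smooth boundary of $D$, it either crosses an interior rectangle, or crosses a rectangle that straddles $\partial D$ in the direction parallel to $\partial D$. Lemma A applies in both cases. So the number of interfaces crossing an annulus of ratio two has bounded mean, in the plane and along $\partial D$.

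## B Estimates for the colors

### B.1 Lower bounds given $\Gamma$

We use an identity from [AGMT]. In a quadrilateral made of free cells, explore successively the leftmost monochromatic top-to-bottom crossings, and let $X$ be their number. Their colors are independent and fair, so
$$P_\Gamma(\text{no white top-to-bottom crossing})=E_\Gamma2^{-X}.$$
Each change of color between successive crossings produces a crossing interface. By Lemma A, $X$ is therefore tight.

It follows that the $P_\Gamma$-probability of blocking a given annulus, or half-annulus along $\partial D$, is at least $p$ except on an event of probability $o(1)$ as $p\to0$. This is uniform at scales above $L_0/m$.

Separated scales are asymptotically independent, by A.1 and A.2. For $p$ small, the probability that half of the scales between $\epsilon$ and $\sqrt\epsilon$ are bad is at most $C\epsilon^4$. A union bound over centers proves Proposition 1(c).

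### B.2 Concentration

We need the following form of the Schramm–Steif inequality [SSt]. Let $g$ be a function of independent blocks, determined by an exploration that reveals each block with probability at most $\varepsilon$. Let $C_j$ be centered functions of distinct blocks, with $|C_j|\le1$. Then
$$\sum_j\big(E[gC_j]\big)^2\le\varepsilon\,Eg^2 . \tag{13}$$
Indeed, only revealed blocks contribute to $E[g\sum a_jC_j]$, and their contributions are orthogonal martingale increments.

We apply (13) with $C_j$ equal to the indicator of a black circuit around a disc, minus the indicator of a white one. Write $g^b$ and $g^w$ for the values of $g$ when the disc is made black or white. Suppose that $g$ is monotone in the block, and that $g=g^b$ on the first event and $g=g^w$ on the second. Harris' inequality then gives
$$|E[gC_j]|\ge P(\text{black circuit})\,E|g^b-g^w| . \tag{14}$$

Work in units $m=1$. Let $g$ indicate a black path from a segment of length $L$ to the complement of its $cL$-neighborhood, and put $\ell=\log^2L$. By B.1 and independence of scales, there is $c_1>0$ such that, for each $\theta>0$, the following hold in this region with probability at least $1-L^{-3}$.

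- All cells have diameter at most $\ell$.
- Each disc of radius $L^{1/4}$ is joined to distance $L^{1/2}$ with $P_\Gamma$-probability at most $L^{-c_1}$.
- Each disc of radius $10\ell$ is surrounded by a black circuit within radius $L^\theta$, with $P_\Gamma$-probability at least $c(\theta)$.

Determine $g$ by exploring the black clusters of a randomly chosen intermediate contour. Let $\pi_j=E_\Gamma|g^b-g^w|$ for the discs of radius $10\ell$ centered on an $\ell$-grid. Apply (13) and (14) to $O(L^{2\theta})$ subfamilies of separated discs. This gives
$$\sum_j\pi_j^2\le C(\theta)L^{2\theta}\big(L^{-c_1}+L^{-1/2}\big),$$
which tends to zero if $\theta$ is small.

Resampling the loops of the soup rooted in the $j$-th square of the grid changes $E_\Gamma g$ by at most $\pi_j$, outside the exceptional event. By the Efron–Stein inequality, $\operatorname{Var}(E_\Gamma g)\to0$.

The event $\{g=0\}$ is the existence of a white circuit around the segment. By A.3 its probability is bounded below. Hence its $P_\Gamma$-probability is bounded below with probability tending to one. Finitely many segments suffice to prove Proposition 1(b).

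### B.3 Four arms

The argument is that of van den Berg and Nolin [BN], which builds on one of Garban. Let $g$ be the number of black clusters of $B(0,2R')$ that meet both $B(0,R')$ and $\partial B(0,2R')$. It is decreasing in the colors inside $B(0,R')$, and $E_\Gamma g^2\le C$.

Determine $g$ by revealing the outer annulus and the black clusters that touch it. A block of size $R$ in $B(0,R'/2)$ is revealed with probability at most $C(R/R')^c$. If $N\ge4$ strands join the disc of radius $R$ in this block to distance $3R'$, then $g^w-g^b\ge N/2-1$.

By (13) and (14), the sum of $(E_\Gamma[N\mathbf 1_{N\ge4}])^2$ over about $(R'/R)^2$ separated blocks is at most $C(R/R')^c$. Stationarity gives (2).

### B.4 Five strands around a defect

Fix a path $\gamma$ crossing the annulus. Remove the cells adjacent to it, and let $q(\gamma)$ be the probability that the remaining cells contain three crossings of alternating colors of a slightly smaller annulus.

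If $\gamma$ is one of five strands, some path from the defect to the outside avoids it. Adding this path modulo two shows that $\gamma$ has the same probability under $P_u$ as in the even ensemble. Given $\gamma$, the configuration in the slit annulus is in both cases described by independent fair colors. Four further strands imply the event defining $q(\gamma)$.

In the even ensemble, that event and $\gamma$ together force at least four strands. Therefore
$$P_u(N\ge5)\le\sum_\gamma P_\Gamma(\gamma)\,q(\gamma)\le E_\Gamma[N'\mathbf 1_{N'\ge4}],$$
where $N'$ counts the crossings of the smaller annulus.

## C Proof of Lemma 2

All discs are centered at $z$. Let $t$ be the radius in the definition of a clean annulus. There is a unique passage $\gamma$ through $B(R')$ that meets $B(2t)$, so $L$ and $\gamma$ coincide in $B(2t)$. Between any two visits to $B(R)$, the strand $\gamma$ stays in $B(t)$.

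Take two points of $B(R/2)$, on the same side of $L$ but in different components of its complement. By planar duality, they are separated by a crosscut through a single cell. Join each point to $L$ by a path of $\Gamma$ in $B(R)$. The crosscut separates the two endpoints of these paths, so one of its ends lies on the arc of $\gamma$ between them, inside $B(t)$. Its other end then lies in $B(2t)$, hence on $\gamma$.

So one of the two points is in a pocket enclosed by $\gamma$ and that cell, inside $B(R')$. It follows that a component reaching $\partial B(R')$ consists, inside $B(R/2)$, of exactly the points on that side which lie in no such pocket. This gives uniqueness and the local description of $C$. Between two tags in $B(R/2)$, the rim uses cells adjacent to the arc of $\gamma$ between them, so it stays in $B(2t)$. This proves (i).

Given $L$, the ensemble $P_{u,v}$ is obtained by coloring independently the cells not adjacent to $L$, and adding a path from $u$ to $v$ in $C$. The point $v$ is outside $B(2t)$, so it is not enclosed by $\gamma\cup B(R)$. We may therefore extend the path to $\partial B(R')$ by a plane curve avoiding $\gamma\cup B(R)$.

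Take two such extended paths, possibly in different extensions, and close them up along $\partial B(R')$ on the appropriate side of $\gamma$. The resulting cycle has even winding number around $\gamma$. Inside $B(R/2)$, it is thus a sum of boundaries of cells not adjacent to $\gamma$. Adding such boundaries preserves the conditional law. This proves (ii).

Finally, suppose that the label is black and that the outside is replaced by one black cell. The loop containing $\gamma$ then bounds the white cluster adjacent to $\gamma$, so it never enters the black side of $\gamma$. Any path of $C$ from a tag to $\partial B(R')$ still avoids it. This proves (iii). ∎
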